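\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{esint}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=green]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bV}{\boldsymbol{V}}
\newcommand{\bW}{\boldsymbol{W}}
\newcommand{\bR}{\boldsymbol{R}}
\newcommand{\be}{\boldsymbol{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\Large\bf The critical regularity for uniqueness of the transport equation}
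\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many derivatives a divergence-free vector field $\bu\in L^r_tW^{\alpha,q}_x$ needs for weak solutions of the transport equation to be unique in $L^s_tW^{\beta,p}_x$. For all $d\ge2$, $\beta\in[0,1]$ and $p,q,r,s\in[1,\infty]$ we give an explicit exponent $\alpha_*$ such that uniqueness holds if $\alpha>\alpha_*$ and fails if $\alpha<\alpha_*$. The DiPerna--Lions condition, the Obukhov--Corrsin line and the Bru\`e--Colombo--Kumar threshold all appear in this one formula. The uniqueness theorem goes beyond commutator estimates even for fields with less than one derivative. As a corollary, for $\bu\in L^1_tW^{\alpha,q}_x$ all integrable solutions are unique when $\alpha>1+(d-1)/q$, and this exponent is optimal.

\noindent{\bf MR Subject Classification:} 35A02; 35D30; 35Q49.
\end{abstract}

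\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq-TE}
\left\{\begin{aligned}
&\partial_t\rho+\bu\cdot\nabla\rho=0,\\
&\rho\vert_{t=0}=\rho_0
\end{aligned}\right.
\end{equation}
on $[0,T]\times\T^d$, $d\ge2$, for a prescribed integrable field $\bu$ with $\dv\bu=0$ and a datum $\rho_0\in L^1(\T^d)$. A \emph{weak solution} is a function $\rho$ of arbitrary sign such that $\rho,\rho\bu\in L^1_{t,x}$ and
\begin{equation*}
\int_0^T\!\!\int_{\T^d}\rho\,(\partial_t\phi+\bu\cdot\nabla\phi)\,dx\,dt+\int_{\T^d}\rho_0\,\phi(0,\cdot)\,dx=0\quad\text{for all }\phi\in C_c^\infty([0,T)\times\T^d).
\end{equation*}
It is \emph{renormalized} if $f(\rho)$ is a weak solution with datum $f(\rho_0)$ whenever $f\in C^2(\R)$ and $f,f',f''$ are bounded. We ask for which exponents the assumptions
\begin{equation}\label{eq-class}
\bu\in L^r(0,T;W^{\alpha,q}(\T^d)),\qquad \rho\in L^s(0,T;W^{\beta,p}(\T^d))
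\end{equation}
force uniqueness.

\subsection{Background}

The theory starts with DiPerna and Lions \cite{DL89}, who showed that one weak derivative of $\bu$ can replace the Lipschitz condition. Ambrosio \cite{Amb04} extended their theorem to $BV$ fields and bounded densities, and Depauw's example \cite{Dep03} shows that for bounded densities little more can be expected. Later work examined how the answer depends on the integrability and the smoothness of $\rho$. With $d'=d/(d-1)$, the main results in the scale \eqref{eq-class} are the following.
\begin{enumerate}[(I).]
\item \cite{DL89} (DiPerna and Lions): uniqueness for $\alpha=1$, $\beta=0$, $\frac1q+\frac1p\le1$ and $\frac1r+\frac1s\le1$.
\item \cite{MS18,MS20} (Modena, Sz\'ekelyhidi, Sattig): non-uniqueness for $\alpha=1$, $\beta=0$, $r=s=\infty$ and $\frac1q+\frac1p>1+\frac1d$. Bru\`e, Colombo and Kumar \cite{BCK} enlarged the range to $\frac1q+\frac1{d'p}>1$.
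\item \cite{CL21,CL22} (Cheskidov and Luo): non-uniqueness for $\alpha=1$, $r=1$ and $s<\infty$. In \cite{CL22} every $q<\infty$ is allowed, and the densities are arbitrarily regular in space. Wu and Zhang \cite{WZ} obtained examples with $r>1$ and $\frac1q+\frac1p<1$; see also Wu \cite{Wu}.
\item \cite{CS,Huy} (Colombo and Sorella; Huysmans): uniqueness for $\alpha=1$, $\beta=0$, $\frac1q+\frac1{d'p}\le1$ and $(q,p)\ne(d,1)$, with $\frac1r+\frac1{d's}\le1$ in \cite{Huy}. Non-negative solutions had been treated in \cite{CC21,BCD21}.
\item \cite{CET94,DEIJ,DDII}: the commutator estimate gives renormalization for $\alpha+2\beta>1$, $\frac1q+\frac2p\le1$ and $\frac1r+\frac2s\le1$. For $p=q=\infty$, dissipative solutions below the Obukhov--Corrsin line $\alpha+2\beta=1$ were constructed in \cite{CCS,EL} for certain finite $s$, and in \cite{BSW} for $r=s=\infty$ and $\alpha<1/3$.
\end{enumerate}

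The theorems in (IV) show that commutators do not give the optimal range. Their proofs use a full derivative of $\bu$, and with it a flow whose stretching is finite along almost every trajectory. For $\alpha<1$ there is no such flow, and we know of no earlier uniqueness theorem for general fields that improves on commutators there. In the other direction, (III) shows that poor integrability in time can defeat any amount of spatial smoothness of $\rho$. Wu and Zhang \cite{WZ} asked how better time integrability of the field changes this. We give the exact rates at which integrability and smoothness, in time and in space, can be exchanged.

\subsection{Main results}

Call a number $k$ \emph{admissible} if $0\le k\le2$ and $\frac1r+\frac ks\le1$. Put $j=j(k)=\frac1q+\frac kp$ and
\begin{equation}\label{eq-F}
F(k)=1-k\beta+d\,(j-1)_++\big((d-1)\min\{1,j\}-dk\big)_+,\qquad
\alpha_*=\min_{k\text{ admissible}}F(k).
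\end{equation}

\begin{theorem}\label{thm}
Let $d\ge2$, $\alpha>0$, $\beta\in[0,1]$ and $p,q,r,s\in[1,\infty]$.
\begin{enumerate}[(i).]
\item Let $\alpha>\alpha_*$. For every divergence-free $\bu\in L^r_tW^{\alpha,q}_x$, every weak solution $\rho\in L^s_tW^{\beta,p}_x$ of \eqref{eq-TE} is renormalized, and it is the only weak solution in this class with its initial datum.
\item Let $\alpha<\alpha_*$. There is a divergence-free $\bu\in L^r_tW^{\alpha,q}_x$ for which \eqref{eq-TE} with $\rho_0=0$ has a non-zero weak solution $\rho\in L^s_tW^{\beta,p}_x$.
\end{enumerate}
\end{theorem}

The first corollary concerns densities that are bounded in time, as in the DiPerna--Lions theory.

\begin{corollary}\label{cor1}
Let $s=\infty$, $0<\alpha<1$ and $0<\beta\le\min\{1,d/p\}$, and suppose that $k_0=(1-\alpha)/\beta$ lies in $[1/d',2)$. Then uniqueness holds if $\frac1q+\frac{k_0}p<1$ and fails if $\frac1q+\frac{k_0}p>1$.
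\end{corollary}
\begin{proof}
We have $F(k)-\alpha\ge(k_0-k)\beta+d(j(k)-1)_+$, with equality for $k\ge k_0$. If $j(k_0)<1$, the right side is negative for $k$ slightly larger than $k_0$. If $j(k_0)>1$, it is positive for all $k$, because $\beta\le d/p$.
\end{proof}

As $k_0$ goes from $1/d'$ through $1$ to $2$, this borderline passes from the integrability condition of (II) and (IV), through that of (I), to that of (V). The second corollary locates the end of the phenomenon in (III).

\begin{corollary}\label{cor2}
If $\alpha>1+(d-1)/q$, then for every divergence-free $\bu\in L^1_tW^{\alpha,q}_x$ and every datum there is at most one weak solution. If $0<\alpha<1+(d-1)/q$ and $s<\infty$, then for some such $\bu$ uniqueness fails in $L^s_tW^{1,\infty}_x$.
\end{corollary}
\begin{proof}
For $r=1$ and $s<\infty$ only $k=0$ is admissible, so $\alpha_*=1+(d-1)/q$. Apply (i) with $\beta=0$, $p=s=1$, and (ii) with $\beta=1$, $p=\infty$.
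\end{proof}

For comparison, $W^{\alpha,q}$ contains non-Lipschitz fields for all $\alpha<1+d/q$.

\begin{remark}
Commutator estimates correspond to $k\in[1,2]$, and the new part of (i) is $k<1$. The gain can be large: for $\rho\in L^\infty_tW^{1,1}_x$ and $\bu\in L^1_tW^{\alpha,d}_x$, the values $k\ge1$ require $\alpha>1$, while $\alpha_*=1/d$. For $p=q=\infty$ one finds $\alpha_*=1-\beta\max\{k:k\text{ admissible}\}$. For $\beta=0$ one has $\alpha_*>1$ exactly when no admissible $k$ satisfies $\frac1q+\frac kp\le\min\{1,d'k\}$.
\end{remark}

\begin{remark}
Part (i) applies to active scalars. Suppose that $\bu$ is obtained from $\rho$ by an operator that is bounded from $W^{\beta,p}$ to $W^{\beta+a,p}$, where $0\le a\le1$. Taking $k=p-1$, we see that weak solutions in $L^p_tW^{\beta,p}_x$ are renormalized if $2-\frac1d\le p\le3$ and $\frac{1-a}p<\beta\le1$. For the surface quasi-geostrophic equation this covers $L^{3/2}_tW^{\beta,3/2}_x$ with $\beta>2/3$.
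\end{remark}

\begin{remark}
We do not treat $\beta>1$ or the borderline $\alpha=\alpha_*$. The theorems in (I) and (IV) lie on this borderline and are not reproved here. Our counterexamples satisfy $\rho\bu\in L^1_{t,x}$, but we do not claim the additional property $\bu\in L^{s'}_tL^{p'}_x$ obtained in \cite{WZ}.
\end{remark}

\begin{remark}
Two ideas in the proof of (i) come from Huysmans \cite{Huy}: the field should be approximated more accurately where the density is large, and the test function should be built from the spheres that are little stretched (Lemma~\ref{lem-test}). We add two others. We sort divergence-free atoms of $\bu$ by the local \emph{oscillation} of $\rho$, and we restart the test function after each local turnover time, which removes the need for a flow of $\bu$. The proof of (ii) uses the interweaving of scales and the asynchronous motion of \cite{BCK}, and the concentration in time of \cite{CL21,CL22}. Each motion is undone after use, which lets us control derivatives of the density.
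\end{remark}

\subsection{Notations}

$W^{\alpha,q}$ is the Sobolev--Slobodeckij space. Thus $W^{0,p}=L^p$, and $W^{\alpha,\infty}=C^\alpha$ for non-integer $\alpha$. Functions on $\T^d$ are regarded as periodic functions on $\R^d$. A prime on an exponent denotes the H\"older conjugate, and $x_+=\max\{x,0\}$. We write $\mathcal D_n$ for the dyadic cubes of $\R^d$ with side $2^{-n}$, $\lambda_Q$ for the side of $Q$, and $cQ$ for the closed concentric cube with side $c\lambda_Q$. The Littlewood--Paley projections are $P_n$, $n\ge0$, and $S_N\bu=\fint\bu+\sum_{n\le N}P_n\bu$. The constants $C,C_0,C_1,c,c_0,c_1$ depend only on $d$. Constants implied by $\lesssim$ may also depend on the exponents and on fixed auxiliary functions.

\section{Main Propositions and the Proof of Theorem~\ref{thm}}

We first split $\bu$ into divergence-free atoms. The antisymmetric matrix with entries $\Omega_n^{ab}=\Delta^{-1}P_n(\partial_bu_a-\partial_au_b)$ satisfies $\dv\Omega_n=P_n\bu$. Let $\{\chi_Q\}_{Q\in\mathcal D_n}$ be a smooth partition of unity, made of translates and dilates of one function, with $\supp\chi_Q\subset2Q$. Set $\bw_Q=\dv(\chi_Q\Omega_n)$. Then
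\begin{equation*}
\dv\bw_Q=0,\qquad\supp\bw_Q\subset2Q,\qquad P_n\bu=\sum_{Q\in\mathcal D_n}\bw_Q .
\end{equation*}
At each time define
\begin{equation*}
U_Q=\|\bw_Q\|_{L^\infty}+\lambda_Q\|\nabla\bw_Q\|_{L^\infty},\qquad
\Theta_Q=\fint_{20Q}\Big|\rho-\fint_{20Q}\rho\Big|,\qquad
\Phi_Q=\min\{\Theta_Q,\ \Theta_Q^{1/d'},\ \lambda_Q^{1-d}\}.
\end{equation*}
Let $U_n,\Theta_n,\Phi_n$ be the step functions with these values on the cubes $Q\in\mathcal D_n$.

\begin{proposition}\label{prop-uniq}
Let $\rho$ be a weak solution of \eqref{eq-TE}. Assume that
\begin{enumerate}[(a).]
\item $\|\rho(t)(\bu-S_N\bu)(t)\|_{L^1}\to0$ as $N\to\infty$, for a.e. $t$;
\item $\sum_n2^n\|U_n\Phi_n^\mu\|_{L^1_tL^{1/\mu}_x}<\infty$ for some $\mu\in(0,1]$.
\end{enumerate}
Then $\rho$ is renormalized.
\end{proposition}

The counterexamples depend on three exponents. At spatial scale $\lambda$, the perturbation of the density has size $\lambda^h$, fills a volume $\lambda^\gamma$, and is present for a total time $\lambda^\sigma$. The regularity of the resulting field is measured by
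\begin{equation}\label{eq-E}
E(h,\gamma,\sigma)=1+\frac\gamma q-\frac\sigma{r'}+\min\Big\{0,\ -2h-\gamma,\ -\frac h{d'}-\gamma,\ d-1-\gamma\Big\}.
\end{equation}

\begin{proposition}\label{prop-non}
Let $\sigma>0$, and let $(h,\gamma)$ be of one of the types
\begin{equation*}
\text{\rm(A)}\ \ 0\le h<\tfrac12,\ 0\le\gamma\le d;\qquad
\text{\rm(B)}\ \ -d\le h<0,\ \gamma=d;\qquad
\text{\rm(C)}\ \ h=-d,\ \gamma=d-1.
\end{equation*}
If $\beta\in[0,1]$, $\beta<h+\frac\gamma p+\frac\sigma s$ and $0<\alpha<E(h,\gamma,\sigma)$, then the conclusion of Theorem~\ref{thm}(ii) holds.
\end{proposition}

\noindent\textbf{Proof of Theorem~\ref{thm}(i).}
It suffices to prove renormalization. Indeed, applying it with $f(z)=z^2/(1+z^2)$ to the difference of two solutions shows that the difference vanishes. Fix an admissible $k$ with $\alpha>F(k)$. The function $\|\bu(t)\|_{W^{\alpha,q}}(1+\|\rho(t)\|_{W^{\beta,p}})^k$ is integrable in time.

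\emph{Case 1: $k\le1$.} If $k=0$ and $q=\infty$, replace $q$ by a large finite exponent, so that $j>0$. Let $\mu=\max\{k,\min\{1,j\}\}$ and $m=k/\mu\in[0,1]$. If $m\ge1/d'$, then $\Phi_Q\le\Theta_Q^m$. If $m<1/d'$, interpolation between the last two bounds defining $\Phi_Q$ gives $\Phi_Q\le\Theta_Q^m\lambda_Q^{-(d-1-dm)}$. A step function $G$ on $\mathcal D_n$ satisfies $\|G\|_{L^{1/\mu}}\le2^{nd(j-\mu)_+}\|G\|_{L^{1/j}}$. By H\"older's inequality and Lemma~\ref{lem-atoms} below,
\begin{equation*}
2^n\|U_n\Phi_n^\mu\|_{L^{1/\mu}}
\le2^{n[1+((d-1)\mu-dk)_++d(j-\mu)_+]}\|U_n\|_{L^q}\|\Theta_n\|^k_{L^p}
\lesssim2^{-n(\alpha-F(k))}\|\bu\|_{W^{\alpha,q}}\|\rho\|_{W^{\beta,p}}^k .
\end{equation*}
This proves condition (b) of Proposition~\ref{prop-uniq}. For (a), observe that
\begin{equation*}
\alpha+\beta>1+d(j-1)_++(d-1)\min\{1,j\}-dk\ge d(j-k)\ge d\Big(\frac1q+\frac1p-1\Big).
\end{equation*}
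Since $\alpha>0$, Sobolev embedding gives $p_1\in[p,\infty]$ and $\epsilon>0$ with $W^{\beta,p}\subset L^{p_1}$ and $W^{\alpha,q}\subset W^{\epsilon,p_1'}$. So $S_N\bu(t)\to\bu(t)$ in $L^{p_1'}$ for a.e. $t$, and (a) follows.

\emph{Case 2: $k>1$.} For $k\ge1$ we have $F(k)=1-k\beta+d(j-1)_+$. If $\beta=0$, then $F(1)\le F(k)$ and Case 1 applies. Let $\beta>0$; we reduce to $j\le1$. If $j>1$ and $\beta\le d/p$, lower $k$ until $k=1$ or $j=1$, which does not increase $F$. If $j>1$ and $\beta>d/p$, define $p_1$ by $\frac1q+\frac k{p_1}=1$ and embed $W^{\beta,p}$ in $W^{\beta_1,p_1}$, with $\beta_1>0$ slightly less than $\beta-d(j-1)/k$. After lowering $\alpha$ if necessary, we may thus assume
\begin{equation*}
j\le1,\qquad 0<\alpha<1,\qquad\alpha+k\beta>1.
\end{equation*}

The rest is the commutator argument of \cite{CET94}. Let the index $\ell$ denote convolution in space with a standard mollifier $\eta_\ell$. Then $\partial_t\rho_\ell+\bu_\ell\cdot\nabla\rho_\ell=-\dv\bR$, where
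\begin{equation*}
\bR(x)=\frac12\iint\eta_\ell(x-y)\eta_\ell(x-y')(\rho(y)-\rho(y'))(\bu(y)-\bu(y'))\,dy\,dy'.
\end{equation*}
In the Lebesgue space with reciprocal exponent $\frac1p+\frac1q$, both $\bR$ and $\ell\nabla\bR$ have norm $\lesssim\ell^{\alpha+\beta}\|\bu\|_{W^{\alpha,q}}\|\rho\|_{W^{\beta,p}}$. The function $f(\rho_\ell)$ satisfies the weak formulation with field $\bu_\ell$ up to the error $\iint G\dv\bR$, where $G=\phi f'(\rho_\ell)$. Since $f'$ is bounded and H\"older continuous with exponent $k-1$,
\begin{equation*}
\sup_{|y|\le\ell}\|G(\cdot+y)-G\|_{L^{p/(k-1)}}\lesssim\ell^{(k-1)\beta}(1+\|\rho\|_{W^{\beta,p}})^{k-1}.
\end{equation*}
Write $\int G\dv\bR=\int(G-G_\ell)\dv\bR-\int\nabla G_\ell\cdot\bR$ and use $j\le1$. The error is $O(\ell^{\alpha+k\beta-1})$, and we conclude by letting $\ell\to0$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm}(ii).}
Choose $\bar\beta>\beta$ so close to $\beta$ that \eqref{eq-F}, computed with $\bar\beta$, still gives a value $\bar\alpha_*>\alpha$. Let $\mathcal K=\{(k,\mu):0\le k\le2\mu\le2\}$. The minimum in \eqref{eq-E} equals the minimum over $\mathcal K$ of the piecewise linear function $-kh-\mu\gamma+((d-1)\mu-dk)_+$, as one sees from its values at $(0,0)$, $(2,1)$, $(1/d',1)$ and $(0,1)$. For $h=\bar\beta-\gamma/p-\sigma/s$ this gives
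\begin{equation*}
E=\min_{(k,\mu)\in\mathcal K}\Big\{1-k\bar\beta+((d-1)\mu-dk)_++\gamma(j-\mu)+\sigma\Big(\frac ks-\frac1{r'}\Big)\Big\}.
\end{equation*}
The expression in braces is continuous and convex on the compact convex set $\mathcal K$, and it is affine in $(\gamma,\sigma)\in[0,d]\times[0,\infty)$. By the minimax theorem, the supremum over $(\gamma,\sigma)$ commutes with the minimum. Therefore
\begin{equation*}
\sup_{\gamma,\sigma}E=\min_{(k,\mu)\in\mathcal K,\ k\text{ admissible}}\big\{1-k\bar\beta+((d-1)\mu-dk)_++d(j-\mu)_+\big\}\ge\bar\alpha_*,
\end{equation*}
because on $0\le\mu\le1$ the last expression is smallest at $\mu=\min\{1,j\}$. Hence there is a triple with $E>\alpha$, $0\le\gamma\le d$ and
\begin{equation}\label{eq-constraints}
\sigma\ge0,\qquad h+\gamma/p+\sigma/s\ge\bar\beta.
\end{equation}

If $h\ge0$, then $0<E\le1-2h$, so $(h,\gamma)$ is of type (A). If $h<0$, replace $h$ by $\max\{h,-d\}$ and then $\gamma$ by $\max\{\gamma,-h/d'\}$. This preserves \eqref{eq-constraints} and does not decrease $E$. Now $(h,\gamma)$ lies in the quadrilateral $-d\le h\le0$, $-h/d'\le\gamma\le d$, whose corners are $(0,0)$, $(0,d)$, $(-d,d)$ and $(-d,d-1)$.

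On the polyhedron defined by this quadrilateral and \eqref{eq-constraints}, the function $E$ is affine and bounded above, so it attains its maximum at a vertex. At a vertex, either $(h,\gamma)$ is a corner of the quadrilateral, or it lies on a side and both inequalities in \eqref{eq-constraints} are equalities. In the second case $h>-\gamma$, which leaves only the sides $h=0$ and $\gamma=d$. In all cases $(h,\gamma)$ is of type (A), (B) or (C). Increase $\sigma$ slightly to make it positive, and apply Proposition~\ref{prop-non}. \qed

\section{Technical tools}

\subsection{Estimates on the atoms}

\begin{lemma}\label{lem-atoms}
For $\alpha>0$ and $\beta\in[0,1]$,
\begin{equation*}
\|U_n\|_{L^q}\lesssim2^{-n\alpha}\|\bu\|_{W^{\alpha,q}},\qquad\|\Theta_n\|_{L^p}\lesssim2^{-n\beta}\|\rho\|_{W^{\beta,p}}.
\end{equation*}
Moreover, every Lipschitz function $\phi$ satisfies
\begin{equation}\label{eq-flux}
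\Big|\int\rho\,\bw_Q\cdot\nabla\phi\,dx\Big|\le C|Q|\,U_Q\Theta_Q\Lip\phi .
\end{equation}
\end{lemma}
\begin{proof}
The embedding $W^{d,1}\subset L^\infty$ on $2Q$ gives $U_Q\le C\sum_{i\le d+2}\lambda_Q^{i-1}\fint_{2Q}|\nabla^i\Omega_n|$. By Jensen's and Bernstein's inequalities, $\|U_n\|_{L^q}\lesssim\|P_n\bu\|_{L^q}\lesssim2^{-n\alpha}\|\bu\|_{W^{\alpha,q}}$. Next, $\|\Theta_n\|_{L^p}\lesssim\sup_{|y|\le C2^{-n}}\|\rho(\cdot+y)-\rho\|_{L^p}$, which gives the second bound. Finally $\int\bw_Q\cdot\nabla\phi=0$, so in \eqref{eq-flux} we may subtract from $\rho$ its mean over $20Q$.
\end{proof}

\subsection{Transported test functions}

The next lemma adapts the selection of good radii in \cite[Lemmas 2.4--2.6]{Huy}. Its point is that the atoms in $\mathcal H$ may have large gradients: only the sum of their amplitudes must be small.

\begin{lemma}\label{lem-test}
There is $c_0>0$ with the following property. Let $\bV$ be a divergence-free field on $[t_0,t_1]\times\R^d$, bounded together with each of its spatial derivatives. Let $Z$ be a Lipschitz curve, $\ell>0$, and $\int_{t_0}^{t_1}\kappa\,dt\le c_0$. Let $\mathcal H(t)$ be finite families of dyadic cubes and $U_Q(t)\ge0$, all measurable in $t$. Suppose that for a.e. $t$ and all $y\in B(Z(t),4\ell)$,
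\begin{equation}\label{eq-hyp}
|\bV(t,y)-\dot Z(t)|\le\ell\kappa,\qquad
|\nabla\bV(t,y)|\le\kappa+\sum_{Q\in\mathcal H(t):\,y\in2Q}\frac{U_Q}{\lambda_Q},\qquad
\sum_{Q\in\mathcal H(t)}U_Q\le\ell\kappa .
\end{equation}
Then there is a Lipschitz solution of $\partial_t\phi+\bV\cdot\nabla\phi=0$ with
\begin{equation*}
0\le\phi\le\ell,\qquad\Lip\phi(t)\le C,\qquad\supp\phi(t)\subset B(Z(t),4\ell),\qquad\int\phi(t)\,dx=\text{const}\ge c\,\ell^{d+1}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $X_t$ be the flow of $\bV$ with $X_{t_0}=\mathrm{id}$, and let $\mathcal R(t,y)=|X_t^{-1}(y)-Z(t_0)|$. If $c_0\le1/2$, the first bound in \eqref{eq-hyp} shows that $\{\mathcal R(t,\cdot)\le2\ell\}\subset B(Z(t),3\ell)$ for all $t$. For $R\in[\ell,2\ell]$ define
\begin{equation*}
\Gamma_R(t)=\int_{t_0}^t\ \sum_{Q\in\mathcal H(\tau):\,R\in\mathcal R(\tau,2Q)}\frac{U_Q(\tau)}{\lambda_Q}\,d\tau,\qquad
I_t=\{R\in[\ell,2\ell]:\Gamma_R(t)\le1\}.
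\end{equation*}
The sets $I_t$ decrease in $t$. If $\mathcal R(t,y)\in I_t$, the integral of $|\nabla\bV|$ over $[t_0,t]$ along the trajectory through $(t,y)$ is at most $2$. By Gr\"onwall's inequality, $|\nabla\mathcal R(t,y)|\le e^2$ at such points. The one-dimensional area formula on the segment from $y$ to $y'$ then gives
\begin{equation}\label{eq-area}
\big|I_t\cap[\mathcal R(t,y),\mathcal R(t,y')]\big|\le e^2|y-y'|\qquad\text{for all }y,y'.
\end{equation}
Taking the points of $2Q$ where $\mathcal R(t,\cdot)$ is smallest and largest, we get $|I_t\cap\mathcal R(t,2Q)|\le C\lambda_Q$. Hence
\begin{equation*}
\big|[\ell,2\ell]\setminus I_{t_1}\big|\le\int_\ell^{2\ell}\min\{1,\Gamma_R(t_1)\}\,dR
\le\int_{t_0}^{t_1}\!\!\int_{I_t}\partial_t\Gamma_R\,dR\,dt
\le C\int_{t_0}^{t_1}\sum_{Q\in\mathcal H(t)}U_Q\,dt\le Cc_0\ell\le\frac\ell2
\end{equation*}
if $c_0$ is small. Set $\phi(t,y)=|I_{t_1}\cap[\mathcal R(t,y),\infty)|$. This function is Lipschitz in $(t,y)$ and constant along the trajectories of $\bV$, so its integral is constant. It vanishes where $\mathcal R\ge2\ell$ and is at least $\ell/2$ where $\mathcal R\le\ell$. By \eqref{eq-area}, $\Lip\phi(t)\le e^2$.
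\end{proof}

\subsection{Blobs and their transport}

Let $\varphi(x)=\prod_{i=1}^d(1-|x_i|)_+$. The \emph{blob} of width $a$ and center $z$ is $\varphi_{a,z}(x)=a^{-d}\varphi((x-z)/a)$, and it has integral one. For an integer $K\ge1$, $\varphi$ is multilinear on each cell of the grid $K^{-1}\Z^d$. Therefore
\begin{equation}\label{eq-refine}
\varphi_{a,z}=\sum_{i\in\Z^d}K^{-d}\varphi(i/K)\,\varphi_{a/K,\,z+ai/K},
\end{equation}
with at most $(2K)^d$ non-zero terms. We use the following terminology.
\begin{itemize}
\item A \emph{task} is an expression $m(\varphi_{a,z}-\varphi_{a',z'})$. Its \emph{mass} is $|m|$, its \emph{length} is $\ell=a+a'+|z-z'|$, and its \emph{domain} is the ball $B(z,2d\ell)$, which contains its support.
\item A \emph{batch} is a finite family of tasks with disjoint domains. We identify it with its sum.
\item A \emph{step} is a pair $(\bW,g)$, where $\bW\in C^\infty_c(\R^d;\R^d)$ is divergence-free and $g$ is a batch. Its \emph{effect} is $g\circ Y_{-1}$, where $Y_t$ is the flow of $\bW$.
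\end{itemize}

\begin{lemma}\label{lem-move}
Let $\lambda>0$, $A\ge1$ and $0<|y|\le A\lambda$. Let $\mathcal Z$ be a finite set of points at mutual distance at least $\lambda$, and let $m_z\in\R$. Then
$\sum_{z\in\mathcal Z}m_z(\varphi_{\lambda,z+y}-\varphi_{\lambda,z})$
is the sum of the effects of at most $C$ steps with the following properties.
\begin{enumerate}[(i).]
\item Each $z\in\mathcal Z$ contributes the two tasks $\mp m_z(\varphi_{\lambda,z}-\varphi_{\lambda,z^*})$, to different steps. Here $|z^*-z|=6d\lambda$, so the lengths are at most $7d\lambda$. The effects are $m_z(\varphi_{\lambda,z^*}-\varphi_{\lambda,z})$ and $m_z(\varphi_{\lambda,z+y}-\varphi_{\lambda,z^*})$.
\item The field of a step is supported in the balls $B(z,4dA\lambda)$ about the points that contribute to it. It satisfies $|\nabla^i\bW|\le C(d,i)A\lambda^{1-i}$, and $\Lip Y_t\le C_0A$ for $|t|\le1$.
\end{enumerate}
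\end{lemma}
\begin{proof}
Scale to $\lambda=1$ and choose orthonormal coordinates with $y=|y|\be_1$. Each blob is supported within distance $\sqrt d$ of its center. Fix a smooth divergence-free field $\bW_0$ that equals $\be_1$ on $B(0,2d)$ and is supported in $B(0,3d)$, for instance $(\partial_2,-\partial_1,0,\dots,0)(x_2\chi)$ with a cutoff $\chi$. Let $\Lambda=\mathrm{diag}(A,1,\dots,1)$ and $z^*=z+6d\be_2$. For $z\in\mathcal Z$ let $\nu(z)\in\Z^d$ be determined by $\Lambda^{-1}z\in\nu(z)+[0,1)^d$.

Split $\mathcal Z$ into at most $C$ classes such that, within each class, distinct points are at least $30d^2$ apart and distinct values of $\nu$ are at least $12d$ apart. For one class let
\begin{equation*}
\bW(x)=\frac{|y|}A\sum_\nu\Lambda\bW_0(\Lambda^{-1}x-\nu),\qquad g=\sum_zm_z(\varphi_{1,z}-\varphi_{1,z^*}),
\end{equation*}
where $z$ runs over the class and $\nu$ over the distinct values of $\nu(z)$. The tasks in $g$ have disjoint domains, and the terms of $\bW$ have disjoint supports. In the variable $\Lambda^{-1}x$ the field has bounded derivatives, so its flow is $C$-Lipschitz for $|t|\le1$. This gives (ii).

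If $x\in\supp\varphi_{1,z}$ and $0\le t\le1$, then $|\Lambda^{-1}(x+ty)-\nu(z)|\le2\sqrt d+1\le2d$. Hence $Y_1$ translates this blob by $y$. If $x\in\supp\varphi_{1,z^*}$, then $4d\le|\Lambda^{-1}x-\nu(z)|\le8d$, so $\bW(x)=0$ and this blob does not move. The steps $(0,-g)$ and $(\bW,g)$ thus have the effects stated in (i).
\end{proof}

\section{Proof of Proposition~\ref{prop-uniq}}

Let $a_n(t)=2^n\|U_n\Phi_n^\mu(t)\|_{L^{1/\mu}}$. By (b), $a=\sum_na_n$ belongs to $L^1(0,T)$. Call $Q\in\mathcal D_n$ \emph{strong} at time $t$ if $U_Q>\lambda_Qa_n$, and \emph{mild} otherwise. Then
\begin{equation}\label{eq-budget}
\sum_{Q\in\mathcal D_n\text{ strong},\ Q\subset[0,1]^d}|Q|\frac{U_Q}{\lambda_Q}\Phi_Q\le a_n .
\end{equation}
Indeed, if $a_n>0$ the left side is at most $a_n^{1-1/\mu}\int(2^nU_n)^{1/\mu}\Phi_n=a_n$, and if $a_n=0$ it vanishes.

Let $\mathcal T\subset[0,T]$ be the set of full measure on which $\rho(t)$ is integrable and agrees with the representative that is continuous in the sense of distributions. We include $0\in\mathcal T$, with $\rho(0)=\rho_0$. By mollifying the test function, we see that
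\begin{equation}\label{eq-weak}
\int\rho\phi\,dx\,\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int\rho\,(\partial_t\phi+\bu\cdot\nabla\phi)\,dx\,dt
\end{equation}
for $t_0,t_1\in\mathcal T$ and all Lipschitz $\phi$ with compact support in $[t_0,t_1]\times\R^d$.

\subsection{Constructing the reference flow}

Fix $\ell=2^{-n_0}$. Use (a), Egorov's theorem and $\rho\bu\in L^1_{t,x}$ to choose $N\ge n_0$ and $\mathcal G\subset[0,T]$ such that $\|\bu(t)\|_{L^1}$ is bounded on $\mathcal G$, $|[0,T]\setminus\mathcal G|\le\ell$, and
\begin{equation*}
\bv=\mathbf 1_{\mathcal G}S_N\bu,\qquad\bR=\rho(\bu-\bv)\qquad\text{satisfy}\qquad\|\bR\|_{L^1_{t,x}}\le\ell^2 .
\end{equation*}
Let $Z_t$ be the measure-preserving flow of $\bv^\ell=\mathbf 1_{\mathcal G}S_{n_0}\bu$, with $Z_0=\mathrm{id}$. For $z\in\R^d$ write $B_z=B(z,4\ell)$, and let $\mathcal N(t,z)$ be the family of strong cubes $Q$ for which $2Q$ meets $B_z$. Define
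\begin{gather*}
\bar\rho(t,z)=\fint_{B_z}\rho,\qquad
\omega(t,z)=\min\Big\{1,\fint_{B_z}|\rho-\bar\rho(t,z)|\Big\},\\
\zeta(t,z)=1+a(t)+\sum_{Q\in\mathcal N,\ \lambda_Q\ge\ell}\frac{U_Q}{\lambda_Q},\qquad
b(t,z)=\ell^{-d}\sum_{Q\in\mathcal N,\ \lambda_Q<\ell}|Q|\frac{U_Q}{\lambda_Q}\Phi_Q+\ell^{-d-1}\int_{B_z}|\bR| .
\end{gather*}
The function $\zeta$ is the local turnover rate. Its integral need not stay bounded as $\ell\to0$, but the following holds.

\begin{lemma}\label{lem-small}
As $\ell\to0$, $\int_{\T^d}\omega(t,z)\,dz\to0$ for each $t\in\mathcal T$, and $\int_0^T\!\int_{\T^d}(\zeta\omega+b)\,dz\,dt\to0$.
\end{lemma}
\begin{proof}
The first claim is the continuity of translations in $L^1$. Since $\omega\le1$, dominated convergence gives $\iint(1+a)\omega\to0$. By Fubini's theorem and \eqref{eq-budget}, $\iint b\le C\sum_{n>n_0}\int a_n\,dt+C\ell\to0$.

If $\lambda_Q\ge\ell$ and $2Q$ meets $B_z$, then $z\in10Q$. For every $z\in10Q$ we have $B_z\subset20Q$. By periodicity, the remaining part of $\iint\zeta\omega$ is at most
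\begin{equation*}
\int_0^T\sum_{Q\subset[0,1]^d\text{ strong},\ \lambda_Q\ge\ell}\frac{U_Q}{\lambda_Q}\int_{10Q}\omega\,dz\,dt,\qquad\text{where}\quad
\int_{10Q}\omega\,dz\le C|Q|\min\{1,\Theta_Q\}\le C|Q|\Phi_Q .
\end{equation*}
For fixed $Q$ and $t\in\mathcal T$ the inner integral tends to zero. By \eqref{eq-budget}, dominated convergence applies.
\end{proof}

\subsection{Estimate over one turnover time}

Fix a trajectory $Z(t)=Z_t(x)$, and evaluate $\bar\rho,\omega,\zeta,b,\mathcal N$ at $(t,Z(t))$.

\begin{lemma}\label{lem-turn}
There is $c_1\in(0,1)$ such that if $t_0<t_1$ lie in $\mathcal T$, $\int_{t_0}^{t_1}(\zeta+b)\,dt\le c_1$ and $\omega(t_0),\omega(t_1)<1$, then
\begin{equation*}
|\bar\rho(t_1)-\bar\rho(t_0)|\le C\Big(\omega(t_0)+\omega(t_1)+\int_{t_0}^{t_1}b\,dt\Big).
\end{equation*}
\end{lemma}
\begin{proof}
For $t\in\mathcal G$, call a strong cube with $2^{-N}\le\lambda_Q<\ell$ \emph{heavy} if $\Theta_Q\ge(\ell/\lambda_Q)^d$, and \emph{light} otherwise. For $t\notin\mathcal G$ no cube is heavy or light. The definition of $\Phi_Q$ and $\ell\le1$ give
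\begin{equation}\label{eq-heavy}
\Phi_Q\ge(\ell/\lambda_Q)^{d-1}\quad\text{if $Q$ is heavy},\qquad
\Phi_Q\ge\Theta_Q\lambda_Q/\ell\quad\text{if $Q$ is light}.
\end{equation}
Let $\bV=\bv-\sum_{Q\text{ light}}\bw_Q$, and let $\mathcal H(t)$ consist of the heavy cubes in $\mathcal N$. We check \eqref{eq-hyp} with $\kappa=C(\zeta+b)$.

The first inequality in \eqref{eq-heavy} gives $\sum_{\mathcal H}U_Q\le\ell b$. On $B_{Z(t)}$, the field $\bV$ is the sum of $\bv^\ell$, of mild atoms with $\lambda_Q<\ell$, and of the atoms in $\mathcal H$. Each point lies in at most $3^d$ of the cubes $2Q$ of a given size. Hence $|\nabla\bv^\ell|\le C\zeta$ on this ball, while the sum of the small mild atoms has size at most $C\ell a$ and gradient at most $Ca$. Since $\dot Z=\bv^\ell(t,Z)$, all three bounds in \eqref{eq-hyp} follow.

If $c_1$ is small, Lemma~\ref{lem-test} provides a test function $\phi$. By \eqref{eq-weak}, \eqref{eq-flux} and the second inequality in \eqref{eq-heavy},
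\begin{equation*}
\Big|\int\rho\phi\,dx\,\Big|_{t_0}^{t_1}\Big|
=\Big|\int_{t_0}^{t_1}\!\!\int\Big(\bR+\rho\sum_{Q\in\mathcal N\text{ light}}\bw_Q\Big)\cdot\nabla\phi\,dx\,dt\Big|
\le C\ell^{d+1}\int_{t_0}^{t_1}b\,dt .
\end{equation*}
Divide by the constant $\int\phi\,dx\ge c\ell^{d+1}$. The weight $\phi/\int\phi$ is supported in $B_{Z(t)}$ and bounded by $C\ell^{-d}$. So at time $t_i$ the weighted mean of $\rho$ differs from $\bar\rho(t_i)$ by at most $C\omega(t_i)$.
\end{proof}

\subsection{Conclusion}

Let $t\in\mathcal T$, $t>0$. We claim that along every trajectory
\begin{equation}\label{eq-chain}
\min\{1,|\bar\rho(t)-\bar\rho(0)|\}\le C\mathcal E,\qquad
\mathcal E=\omega(0)+\omega(t)+\int_0^t(\zeta\omega+b)\,d\tau .
\end{equation}
Put $\delta=c_1/3$. We may assume $\mathcal E<\delta$, since otherwise the claim is trivial. Cut $[0,t]$ into consecutive intervals $H_1,\dots,H_n$ with $\int_{H_i}\zeta=\delta$ for $i<n$ and $\int_{H_n}\zeta\le\delta$. For $i<n$ choose an interior point $t_i\in H_i\cap\mathcal T$ with
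\begin{equation*}
\omega(t_i)\le\delta^{-1}\int_{H_i}\zeta\omega\,d\tau<1 .
\end{equation*}
Set $t_0=0$ and $t_n=t$. On each $[t_{i-1},t_i]$ we have $\int\zeta\le2\delta$ and $\int b\le\delta$, so Lemma~\ref{lem-turn} applies. Summing over $i$ gives \eqref{eq-chain}, with a constant independent of $n$.

Integrate \eqref{eq-chain} over $x\in\T^d$. The maps $Z_\tau$ preserve measure, so the right side tends to zero by Lemma~\ref{lem-small}. Also $\bar\rho(t,\cdot)\to\rho(t)$ in $L^1$ for $t\in\mathcal T$. Therefore
\begin{equation*}
\rho_0\circ Z_t^{-1}\to\rho(t)\quad\text{in measure as }\ell\to0,\text{ for every }t\in\mathcal T .
\end{equation*}
The function $f(\rho_0)\circ Z_t^{-1}$ solves \eqref{eq-TE} with field $\bv^\ell$ and datum $f(\rho_0)$. It converges to $f(\rho)$ boundedly and in measure, and $\bv^\ell\to\bu$ in $L^1_{t,x}$. Hence $f(\rho)$ is a weak solution. \qed

\section{Proof of Proposition~\ref{prop-non}}

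We build a solution on $[0,4]\times\R^d$ with compact support in space. Rescaling $t$ and $x$ then places it in $[0,T]\times\T^d$. The plan is to produce one task from the zero density by means of smooth flows and smaller tasks, and to repeat this for each smaller task.

\subsection{Setting the parameters}

We may assume that $C_0\ge2d$ in Lemma~\ref{lem-move}. Let $K_0$ be a large integer depending only on $d$, and let $L$ be a large integer, to be fixed last. Set $\Pi=\lceil L^{d-\gamma}\rceil$ and
\begin{equation*}
K=L,\ \ J=\lceil L^h\rceil\quad\text{for type (A)};\qquad
K=K_0\lceil L^{1+h/d}\rceil,\ \ J=1\quad\text{for types (B), (C)}.
\end{equation*}
Thus $\Pi=1$ for type (B) and $\Pi=L$ for type (C). Define
\begin{equation*}
A=\frac K{2C_0J},\qquad\lambda_n=L^{-n},\qquad M_n=(JK^d)^{-n}.
\end{equation*}
For large $L$ we have
\begin{equation}\label{eq-param}
K_0J^2\le K\le L,\qquad L^\sigma\ge2,\qquad A\ge2,\qquad4dA\lambda_{n+1}\le\lambda_n .
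\end{equation}
Constants denoted by $C_L$ may depend on $L$ and on the exponents, but not on $n$.

Every task of \emph{level} $n$ will have mass at most $M_n$ and widths at least $\lambda_n$. The only batch of level $0$ is the task $g_0=\varphi_{1,0}-\varphi_{1,\be_1}$, whose length is $3$. To each batch of level $n$ we assign a \emph{weight} $\mathsf w\ge1$. It is $1$ for types (A) and (C). For type (B) each batch will be a single task, of length $\ell$, and $\mathsf w=\ell/\lambda_n$.

\subsection{Expanding a batch}

\begin{lemma}\label{lem-expand}
One can write, recursively, each batch of level $n$ as the sum of the effects of a finite sequence of steps, whose batches form level $n+1$, so that the following holds.
\begin{enumerate}[(i).]
\item A batch of level $n$ has at most $2\Pi^n$ tasks. The fields and tasks of its steps are supported in the domains of these tasks. Each field is zero or is a sum of fields given by Lemma~\ref{lem-move} with $\lambda=\lambda_{n+1}$, with disjoint supports.
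\item The total length of all tasks of level $n$ satisfies $\mathcal L_n\le3(C_1J^2K^{d-1})^n$.
\item The weights of the batches produced by a batch of weight $\mathsf w$ add up to at most $D\mathsf w$, where
\begin{equation*}
D=C_1J^2L^d/\Pi\ \text{ for (A)},\qquad D=C_1K^{d-1}L\ \text{ for (B)},\qquad D=C_1K^d\ \text{ for (C)}.
\end{equation*}
\item Every partial sum $\xi$ of the sequence of effects satisfies, for $\bar p\in\{p,\infty\}$,
\begin{equation}\label{eq-partial}
\|\xi\|_{L^{\bar p}}+\lambda_n\|\nabla\xi\|_{L^{\bar p}}\le C_LM_n\lambda_n^{-d}(\Pi^n\lambda_n^d)^{1/\bar p}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Consider first one task $m(\varphi_{a,z}-\varphi_{a',z'})$ of level $n$ and length $\ell$, and write $\lambda=\lambda_{n+1}$. Note that $a/K,\,a'/K\ge\lambda$. By \eqref{eq-refine}, the task is the sum of $J$ copies of
\begin{equation}\label{eq-split}
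\sum_im_i\big[(\varphi_{a/K,z_i}-\varphi_{\lambda,z_i})+(\varphi_{\lambda,z_i}-\varphi_{\lambda,z_i'})+(\varphi_{\lambda,z_i'}-\varphi_{a'/K,z_i'})\big].
\end{equation}
Here $z_i=z+ai/K$, $z_i'=z'+a'i/K$ and $|m_i|\le M_{n+1}$, and there are at most $(2K)^d$ indices $i$. The two outer terms are tasks of level $n+1$ with length at most $2\ell/K$. Each is used as a step with zero field.

The middle term is a telescoping sum of $n_i$ \emph{moves} $m_i(\varphi_{\lambda,x+y_i}-\varphi_{\lambda,x})$ along the segment from $z_i'$ to $z_i$, where
\begin{equation*}
n_i=\Big\lceil\frac{|z_i-z_i'|}{A\lambda}\Big\rceil\le\frac{C\ell}{A\lambda},\qquad y_i=\frac{z_i-z_i'}{n_i}.
\end{equation*}
There are no moves if $z_i=z_i'$. We expand the moves by Lemma~\ref{lem-move}, in groups specified below. Each move produces two tasks of length at most $7d\lambda$. So the total length of the new tasks is at most
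\begin{equation}\label{eq-length}
CJK^d\Big(\frac\ell K+\frac\ell A\Big)\le C_1J^2K^{d-1}\ell ,
\end{equation}
which proves (ii).

All the segments lie in the closed ball of radius $\sqrt d\,\ell$ about $z$. The new domains have radius at most $C\ell/K\le\ell$, and the new fields are supported within distance $4dA\lambda\le\ell$ of the segments. Thus everything lies in the domain of the original task. We may therefore expand all tasks of a batch simultaneously, by merging their first steps, then their second steps, and so on. It remains to group the moves.

\emph{Type (A).} Inductively $a=a'=\lambda_n$, $z\ne z'$ and $\ell\le7d\lambda_n$. Since $K=L$, the outer terms in \eqref{eq-split} vanish, and we omit them. The numbers $n_i\le CJ$ and the vectors $y_i$ do not depend on $i$. Fix one of the $J$ copies and a position along the segments. The corresponding moves, one for each $i$, start from points of a lattice of mesh $\lambda$. Divide them into at most $CL^d/\Pi$ groups of at most $\Pi$ moves, and apply Lemma~\ref{lem-move} to each group. In total there are at most $CJ^2L^d/\Pi$ steps, each with at most $\Pi$ tasks.

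\emph{Type (B).} Treat the indices $i$ one after another. For each of them apply Lemma~\ref{lem-move} to the moves one at a time, in their order along the segment. Every batch is then a single task, and (iii) follows from \eqref{eq-length}.

\emph{Type (C).} Again treat the indices one after another, but apply Lemma~\ref{lem-move} to all $n_i$ moves at once. This is allowed, because either $n_i\le1$ or $|y_i|\ge A\lambda/2\ge\lambda$. There are at most $CK^d$ steps. The tasks of any one step have total length at most $C\ell/K\le\ell$. By induction every batch has total length at most $3$, so a batch of level $n$ has at most $2/\lambda_n=2\Pi^n$ tasks.

This proves (i) and (iii). For (iv), we count the blobs in a partial sum coming from one task. For type (A) there are at most $C_L$. For types (B) and (C), each finished index leaves two blobs. The current index leaves at most $C$ blobs for type (B), by telescoping. For type (C) it leaves at most $C_L\ell/\lambda_n$ blobs, with bounded overlap. Summing over the disjoint domains of the batch, we find that $\xi$ is a combination of at most $C_L\Pi^n$ blobs with overlap at most $C_L$. Their coefficients are at most $CM_n$ in size and their widths are at least $\lambda_{n+1}$. This gives \eqref{eq-partial}.
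\end{proof}

From now on we also require $K_0\ge2C_1$. By (ii) and \eqref{eq-param},
\begin{equation}\label{eq-decay}
M_n\mathcal L_n+\lambda_n^d\mathcal L_n\le6\,(C_1J^2/K)^n\le6\cdot2^{-n}.
\end{equation}

\subsection{Constructing the approximate solutions}

Let $\tau_n=(DL^\sigma)^{-n}$. We construct pairs $(\rho^n,\bu^n)$, with $\rho^n$ Lipschitz and $\bu^n$ divergence-free and smooth in space. To each batch $g$ of level $n$ and weight $\mathsf w$ we attach a time interval of length $\mathsf w\tau_n$, called its \emph{pause}. The pauses of level $n$ have disjoint interiors. On the pause of $g$ we have $\bu^n=0$ and $\partial_t\rho^n=g/(\mathsf w\tau_n)$. Outside the pauses of level $n$, the pair solves the transport equation exactly.

We start with $\bu^0=0$ and $\rho^0=\min\{1,t/\mathsf w_0\}\,g_0$, where $\mathsf w_0\le3$ is the weight of $g_0$. The pair $(\rho^{n+1},\bu^{n+1})$ agrees with $(\rho^n,\bu^n)$ outside the pauses of level $n$. Inside such a pause we carry out the steps of its batch in order. If the current density is $\varrho$, the step $(\bW,g')$ takes three consecutive time intervals.
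\begin{enumerate}[(1).]
\item Transport by a constant multiple of $-\bW$ changes $\varrho$ into $\varrho\circ Y_1$.
\item The pause of $g'$ changes this into $\varrho\circ Y_1+g'$.
\item Transport by a constant multiple of $\bW$ changes this into $\varrho+g'\circ Y_{-1}$.
\end{enumerate}
The effects add up to the batch, so $\rho^{n+1}=\rho^n$ at both ends of the pause.

By Lemma~\ref{lem-expand}(iii), the new pauses fill at most a fraction $L^{-\sigma}\le1/2$ of the old one. We divide the remaining time equally among the transport intervals, of which there are at most $2D\mathsf w$. Each of them then has length at least $\tau_n/(4D)$. The pauses of level $n$ have total length at most $3\lambda_n^\sigma$.

\subsection{Estimates on the perturbations}

The three parameters scale as follows, where $o(1)\to0$ as $L\to\infty$, uniformly in $n$:
\begin{equation}\label{eq-scaling}
M_n\lambda_n^{-d}=\lambda_n^{h+o(1)},\qquad\Pi^n\lambda_n^d=\lambda_n^{\gamma+o(1)},\qquad D^n=\lambda_n^{\nu+o(1)}.
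\end{equation}
Here $\nu=-2h-\gamma$, $-h/d'-d$ and $0$ for types (A), (B) and (C) respectively. In each case $\nu$ is the minimum in \eqref{eq-E}.

\begin{lemma}[Estimate on the density]\label{lem-rho}
For all $t$ and $\bar p\in\{p,\infty\}$, the difference $(\rho^{n+1}-\rho^n)(t)$ satisfies \eqref{eq-partial}. Consequently
\begin{equation*}
\|\rho^{n+1}-\rho^n\|_{L^s_tW^{\beta,p}_x}\le C_L\lambda_n^{h+\gamma/p+\sigma/s-\beta+o(1)}.
\end{equation*}
\end{lemma}
\begin{proof}
Consider the pause of a batch $g$ of level $n$, and let $\varrho_0$ be the value of $\rho^n$ at its start. At each time in the pause,
\begin{equation*}
\rho^n=\varrho_0+\vartheta g,\qquad\rho^{n+1}=(\varrho_0+\xi)\circ Y_{t'}
\end{equation*}
for some $\vartheta,t'\in[0,1]$. Here $Y$ is the flow of the current step, and $\xi$ is a convex combination of two consecutive partial sums of effects.

Let $G_n=\sup_t\Lip\rho^n(t)$ and $\bar G_n=M_n\lambda_n^{-d-1}$. By Lemma~\ref{lem-move}(ii) and \eqref{eq-partial},
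\begin{equation*}
G_{n+1}\le C_0A\,(G_n+C_L\bar G_n),\qquad\text{while}\qquad\frac{\bar G_{n+1}}{\bar G_n}=\frac{L^{d+1}}{JK^d}\ge\frac KJ=2C_0A .
\end{equation*}
So $G_{n+1}/\bar G_{n+1}\le\frac12(G_n/\bar G_n+C_L)$, and therefore $G_n\le C_L\bar G_n$ for all $n$. Now write
\begin{equation*}
\rho^{n+1}-\rho^n=(\xi-\vartheta g)+\big[(\varrho_0+\xi)\circ Y_{t'}-(\varrho_0+\xi)\big].
\end{equation*}
The first term satisfies \eqref{eq-partial}, because $g$ is the last partial sum. The second is supported in the support of the current field, whose volume is at most $C_L\Pi^n\lambda_n^d$. Its size is at most $C_L\lambda_n\bar G_n$ and its gradient is at most $C_L\bar G_n$, so it satisfies \eqref{eq-partial} as well.

The last assertion follows by interpolation between $L^p$ and $W^{1,p}$, from \eqref{eq-scaling} and the bound $3\lambda_n^\sigma$ on the total length of the pauses.
\end{proof}

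\begin{lemma}[Estimate on the field and the flux]\label{lem-u}
We have
\begin{equation*}
\|\bu^{n+1}-\bu^n\|_{L^r_tW^{\alpha,q}_x}\le C_L\lambda_n^{E-\alpha+o(1)},\qquad
\|\rho^{n+1}\bu^{n+1}-\rho^n\bu^n\|_{L^1_{t,x}}\le C_L(n+1)2^{-n}.
\end{equation*}
\end{lemma}
\begin{proof}
The field $\bw=\bu^{n+1}-\bu^n$ vanishes outside the pauses of level $n$. At each time its support has volume at most $C_L\Pi^n\lambda_n^d$, and $|\nabla^i\bw|\le C_L\lambda_n^{1-i}/\tau_n$ for $i\le\lceil\alpha\rceil$. By interpolation,
\begin{equation*}
\|\bw\|_{L^r_tW^{\alpha,q}_x}\le C_L\lambda_n^{1-\alpha}D^n\lambda_n^{-\sigma}(\Pi^n\lambda_n^d)^{1/q}\lambda_n^{\sigma/r},
\end{equation*}
and \eqref{eq-scaling} gives the first bound.

Since $\bu^n=0$ on the pauses of level $n$, we have $\rho^{n+1}\bu^{n+1}-\rho^n\bu^n=\rho^{n+1}\bw$. There are at most $\mathcal L_{n+1}/\lambda_{n+1}$ tasks of level $n+1$, and each contributes at most $C_L\lambda_n^{d+1}$ to $\|\bw\|_{L^1_{t,x}}$. Hence $\|\bw\|_{L^1_{t,x}}\le C_L\lambda_n^d\mathcal L_{n+1}$. Lemma~\ref{lem-rho} gives $\|\rho^{n+1}\|_{L^\infty}\le C_L(n+1)(1+M_n\lambda_n^{-d})$. The second bound now follows from \eqref{eq-decay}.
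\end{proof}

\subsection{Conclusion}

Fix $L$ so large that the powers of $\lambda_n$ in the final bound of Lemma~\ref{lem-rho} and the first bound of Lemma~\ref{lem-u} are positive. Then
\begin{equation*}
\rho^n\to\rho\ \text{ in }L^s_tW^{\beta,p}_x,\qquad\bu^n\to\bu\ \text{ in }L^r_tW^{\alpha,q}_x,\qquad\rho^n\bu^n\to\rho\bu\ \text{ in }L^1_{t,x}.
\end{equation*}
All these functions are supported in $B(0,6d)$, and $\dv\bu=0$. A task of level $n$ and length $\ell$ has zero integral, $L^1$ norm at most $2M_n$, and support of diameter at most $C\ell$. Since $\rho^n(0)=0$, every $\phi\in C_c^\infty([0,4)\times\R^d)$ satisfies
\begin{equation*}
\Big|\iint\rho^n(\partial_t\phi+\bu^n\cdot\nabla\phi)\,dx\,dt\Big|\le CM_n\mathcal L_n\|\nabla\phi\|_{L^\infty},
\end{equation*}
which tends to zero by \eqref{eq-decay}. So $\rho$ is a weak solution with zero initial datum. It is not zero, because $\rho(t)=g_0$ for $t\ge3$. \qed

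\end{document}
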